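\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\convex}[1]{\mathbf{M^{(#1)}}}
\newcommand{\concave}[1]{\mathbf{M_{(#1)}}}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{Approx}[lemma]{Approximation Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}
\begin{document}
\title{\bf A Chevet type formula for Gaussian matrices with arbitrary
variances between Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to absolute constants, the expected norm of a Gaussian
matrix with independent centered entries of arbitrary variances, acting between
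two arbitrary finite-dimensional Banach lattices. The formula extends to
injective tensor products of any number of lattices. As a consequence, the
conjecture of Adamczak, Prochno, Strzelecka and Strzelecki on the
$\ell_p\to\ell_q$ norm of such matrices is proved for all
$1\le p,q\le\infty$.
\end{abstract}

Let $A=(a_{ij})$ be an $m\times n$ matrix with nonnegative entries, and
$G_A=(a_{ij}g_{ij})$ with independent standard Gaussian variables $g_{ij}$.
Put
$$
\sigma_A(x):=\Big(\big(\textstyle\sum_j a_{ij}^2x_j^2\big)^{1/2}\Big)_{i\le m},
\qquad x\in\R^n,
$$
and write $L(b):=\max_i\sqrt{\log(i+1)}\,b_i^*$, where $b^*$ is the decreasing
rearrangement of a nonnegative vector $b$. Our aim is the following estimate.

\begin{thmA}
Let $1\le p,q\le\infty$, and define
$$
D_1:=\sup_{\norm{x}_p\le1}\norm{\sigma_A(x)}_q,\qquad
D_2:=\sup_{\norm{y}_{q'}\le1}\norm{\sigma_{A^t}(y)}_{p'},
$$
$$
\rho_i:=\sup_{\norm{x}_p\le1}\sigma_A(x)_i,\qquad
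\kappa_j:=\sup_{\norm{y}_{q'}\le1}\sigma_{A^t}(y)_j .
$$
Then, with constants depending only on $p$ and $q$,
\begin{equation}\label{main}
\E\norm{G_A:\ell_p^n\to\ell_q^m}\asymp D_1+D_2+
\begin{cases}
\E\max_{i,j}|a_{ij}g_{ij}| &\text{if } p\le2\le q,\\
L(\kappa) &\text{if } p\le q\le2,\\
L(\rho) &\text{if } 2\le p\le q,\\
0 &\text{if } q<p.
\end{cases}
\end{equation}
\end{thmA}

Here $\rho_i$ is the $\ell_{2p/(p-2)}$-norm of the $i$-th row if $p>2$, and its
largest entry otherwise. Likewise $\kappa_j$ is the $\ell_{2q/(2-q)}$-norm of the
$j$-th column if $q<2$, and its largest entry otherwise.

Formula \eqref{main} was conjectured by Adamczak, Prochno, Strzelecka and
Strzelecki \cite{apss}. They proved the lower estimate, and the upper estimate up
to logarithms of the dimensions. The case $p=q=2$ is Lata{\l}a's conjecture,
settled by Lata{\l}a, van Handel and Youssef \cite{lvhy}. The range
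$p\le2\le q$ goes back to Gu\'edon, Hinrichs, Litvak and Prochno \cite{ghlp}
and was settled by Lata{\l}a and Strzelecka \cite{ls}. To our knowledge, the
rest of the conjecture has remained open, apart from boundary values of the
exponents.

We deduce \eqref{main} from a formula which needs no geometric assumption.
For lattices $X=(\R^n,\norm{\cdot}_X)$ and $Y=(\R^m,\norm{\cdot}_Y)$ set
$$
W(A;X,Y):=\E\sup_{x\in B_X}\norm{g\cdot\sigma_A(x)}_Y ,
$$
where $g$ is a standard Gaussian vector in $\R^m$ and the product is taken
coordinatewise.

\begin{thmB}
For all finite-dimensional lattices $X,Y$ and all $A$, with absolute constants,
\begin{equation}\label{chevet}
\E\norm{G_A:X\to Y}\asymp W(A;X,Y)+W(A^t;Y',X').
\end{equation}
\end{thmB}

If all $a_{ij}$ are equal, this is Chevet's inequality \cite{chevet} for
lattices. For $X=Y=\ell_2^n$, a comparison with such a process was proposed by
van Handel \cite{vh}, who obtained it from Slepian's lemma when the matrix of
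variances is positive semidefinite. Our proof does not use \cite{lvhy} or
\cite{ls}, and it applies to tensors of any order
(Corollaries~\ref{tensor} and~\ref{tensorlq}).

The lattice setting and the use of factorization were suggested by the work of Defant and Michels \cite{dm} on Kouba's
formula. Following Pisier, they treat injective tensor products of lattices by
splitting off multiplication operators through a Maurey--Rosenthal
factorization, and then interpolating only these factors by Calder\'on
products. Both steps have a counterpart here. The geometric mean of two
matrices $\operatorname{diag}(y)A\operatorname{diag}(x)$, $x,y\ge0$, is again
of this form, and this yields the entropy estimate behind \eqref{chevet}. For
$q<p$, a factorization of $\sigma_A$ through a multiplication operator and an
interpolation space then removes the remaining Gaussian variables.

\section*{Preliminaries}

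By a lattice we mean $\R^n$ with a norm for which $|x|\le|y|$ implies
$\norm{x}\le\norm{y}$. Its unit ball is $B_X$ and its dual is $X'$. We write
$\convex{p}(X)$ and $\concave{q}(X)$ for the $p$-convexity and $q$-concavity
constants. Each of them can be made equal to $1$ by passing to a lattice norm
whose distance from the given one is at most that constant \cite[1.d.8]{lt}.
The symbol $1_J$ denotes the indicator of a set $J$. The letter $C$ stands for
constants which may change from line to line. They are absolute in Sections~1
and~2, and may depend on the exponents afterwards.

For a bounded set $U$ in a Euclidean space let
$w(U):=\E\sup_{u\in U}\langle g,u\rangle$. We need three facts about Gaussian
processes. The first is the majorizing measure theorem of Fernique and
Talagrand \cite[Chapter~2]{tal}: for finite $U$,
\begin{equation}\label{mm}
w(U)\asymp\inf\ \sup_{u\in U}\ \sum_{\nu\ge0}2^{\nu/2}\dist(u,U_\nu),
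\end{equation}
where the infimum runs over all sequences of subsets $U_\nu$ of the space with
$|U_0|=1$ and $|U_\nu|\le2^{2^\nu}$. The second is the Sudakov--Fernique
inequality \cite[7.2.11]{ver}: $w(\varphi(U))\le K\,w(U)$ for every
$K$-Lipschitz map $\varphi$ between subsets of Euclidean spaces. Finally, if
$F_j$ are $b_j$-Lipschitz functions of a standard Gaussian vector, then
\begin{equation}\label{conc}
\E\max_jF_j\le\max_j\E F_j+C\,L(b),\qquad\text{and}\qquad
\E\max_j|g_j|b_j\asymp L(b).
\end{equation}
This follows from Gaussian concentration and \cite[Lemmas 2.3, 2.4]{vh}.

Tensors are written as follows. Let $I_1,\dots,I_d$ be disjoint finite sets,
$I$ their union, $\Omega:=I_1\times\dots\times I_d$, and
$a=(a_\omega)_{\omega\in\Omega}$ nonnegative. We write $i\in\omega$ if $i$ is one
of the coordinates of $\omega$. For $x\in\R^I$ define $v(x)\in\R^\Omega$ and
$M(x)\in\R^I$ by
$$
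v(x)_\omega:=a_\omega\prod_{i\in\omega}x_i,\qquad
M_i(x):=\Big(\sum_{\omega\ni i}v(x)_\omega^2\Big)^{1/2}.
$$
So $v(x)$ arises from $a$ by applying a multiplication operator in each
direction, and $M(x)$ lists the Euclidean norms of its slices. If $X_k$ is a
lattice on $\R^{I_k}$, $k=1,\dots,d$, then the injective norm of the Gaussian
tensor $G_a:=(a_\omega g_\omega)$ is
$$
\norm{G_a}_{X_1\otimes_\varepsilon\dots\otimes_\varepsilon X_d}
=\sup\Big\{\sum_\omega g_\omega v(x)_\omega\ \Big|\
x\in B_{X_1'}\times\dots\times B_{X_d'}\Big\}.
$$

\section{The approximation lemma}

A bound on $M(x)$ gives no control of the coordinates of $x$, which may range
over arbitrarily many orders of magnitude. Nevertheless, $v(x)$ can be
approximated with a bounded number of bits per active coordinate. The proof
counts the values of a sufficient statistic, a device familiar from universal
coding (cf.\ \cite{sht}).

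\begin{Approx}\label{approx}
Let $J\subset I$ with $|J|\le N$, where $N\ge1$, and let $\varepsilon>0$. The set of
all $v(x)$ such that $x$ is supported in $J$ and
\begin{equation}\label{budget}
\sum_{i\in J}\log\big(1+M_i(x)^2/\varepsilon^2\big)\le5N
\end{equation}
is a union of at most $e^{22N}$ sets of Euclidean diameter at most
$7\varepsilon\sqrt N$.
\end{Approx}

\proof There are at most $2^N$ sign patterns on $J$, and each acts as an isometry
on $\R^\Omega$. So it suffices to divide the vectors $x\ge0$ into $e^{21N}$
classes.

For $x\ge0$ supported in $J$, take independent Poisson variables $Z_\omega$ with
means $v(x)_\omega^2/\varepsilon^2$. Let $P_x$ be the law on $\N_0^J$ of the slice sums
$S_i:=\sum_{\omega\ni i}Z_\omega$, $i\in J$. Multiplying the Poisson probabilities
and collecting the powers of each $x_i$, we find
$$
P_x(s)=e^{-\norm{v(x)}_2^2/\varepsilon^2}\,c(s)\prod_{i\in J}x_i^{2s_i},
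$$
where $c(s)\ge0$ does not depend on $x$ (and $0^0=1$).

Given two such vectors $x,y$, form their Calder\'on product $z:=x^{1/2}y^{1/2}$.
Then $v(z)=v(x)^{1/2}v(y)^{1/2}$, so that
$\norm{v(z)}_2^2=\langle v(x),v(y)\rangle$. Since $P_z$ has total mass one,
\begin{equation}\label{affinity}
\begin{split}
\sum_sP_x(s)^{1/2}P_y(s)^{1/2}
&=e^{-(\norm{v(x)}_2^2+\norm{v(y)}_2^2)/(2\varepsilon^2)}
\sum_sc(s)\prod_{i\in J}z_i^{2s_i}\\
&=e^{-\norm{v(x)-v(y)}_2^2/(2\varepsilon^2)} .
\end{split}
\end{equation}

Let $\mathcal S:=\{s\in\N_0^J\mid\sum_i\log(1+s_i)\le10N\}$. Its cardinality
satisfies
$$
|\mathcal S|\le e^{20N}\sum_{s\in\N_0^J}\prod_{i\in J}(1+s_i)^{-2}\le e^{21N}.
$$
If $x$ satisfies \eqref{budget}, then $\E S_i=M_i(x)^2/\varepsilon^2$ and Jensen's
inequality give $\E\sum_i\log(1+S_i)\le5N$. Hence $P_x(\mathcal S)\ge1/2$, and we
can select $s(x)\in\mathcal S$ with $P_x(s(x))\ge e^{-22N}$. Whenever $s(x)=s(y)$,
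the left side of \eqref{affinity} is at least $e^{-22N}$, which means
$\norm{v(x)-v(y)}_2^2\le44N\varepsilon^2$. The level sets of $x\mapsto s(x)$ are the
required classes. \qed

\section{The case of general lattices}

The upper estimate holds for every set of parameters $x$, whether or not it is
a product. Its constant does not depend on $d$.

\begin{prop}\label{upper}
For every bounded set $T\subset\R^I$,
$$
\E\sup_{x\in T}\sum_{\omega\in\Omega}g_\omega v(x)_\omega
\le C\,\E\sup_{x\in T}\sum_{i\in I}|g_i|M_i(x).
$$
\end{prop}

\proof We may assume that $T$ is finite and that the expectation $W$ on the
right is positive. Clearly $w(M(T))\le W$, and
$\norm{v(x)}_2\le\norm{M(x)}_1\le2W$ for $x\in T$. By \eqref{mm} there are sets
$U_\nu\subset\R^I$ with $|U_\nu|\le2^{2^\nu}$ such that
$e_\nu(x):=\dist(M(x),U_\nu)$ satisfies
\begin{equation}\label{sum1}
\sum_\nu2^{\nu/2}e_\nu(x)\le CW,\qquad x\in T.
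\end{equation}
The sets $U_\nu$ will determine the support of an approximation to $x$, and
Lemma~\ref{approx} will take care of its values.

Fix $x\in T$ and put $M:=M(x)$. Let $M^*$ be its decreasing rearrangement,
continued by zeros, and
$\tau_\nu:=(\sum_{l>2^\nu}(M_l^*)^2)^{1/2}$. Since
$\tau_\nu\le\sum_{k\ge\nu}2^{k/2}M^*_{2^k}$,
\begin{equation}\label{sum2}
\sum_\nu2^{\nu/2}\tau_\nu\le C\sum_k2^kM^*_{2^k}\le CW.
\end{equation}
For each $u\in U_\nu$ fix a set $J(u)$ carrying the $2^\nu$ largest of the numbers
$|u_i|$, with $J(u)=I$ if $2^\nu\ge|I|$. Choose $u\in U_\nu$ nearest to $M$ and
write $J:=J(u)$. Let $K$ be a corresponding set for $M$. Then
$$
\norm{M1_{J^c}}_2\le\norm{u1_{J^c}}_2+e_\nu(x)\le\norm{u1_{K^c}}_2+e_\nu(x)
\le\tau_\nu+2e_\nu(x).
$$
The tensor $v(x1_J)$ is obtained from $v(x)$ by deleting the slices with index
outside $J$. Therefore
\begin{equation}\label{cut}
\norm{v(x)-v(x1_J)}_2\le\tau_\nu+2e_\nu(x).
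\end{equation}

Next, let $\varepsilon_\nu$ be the least number of the form $4^{-\nu}2^bW$, $b\in\N_0$,
such that
$$
l^2M_l^*\le4^\nu\varepsilon_\nu\qquad\text{for all }l\le2^\nu .
$$
As $lM_l^*\le2W$, we have $b\le\nu+1$. Moreover,
$l^2M_l^*\le2\sum_{k\le l}kM_k^*$, and so
\begin{equation}\label{sum3}
\sum_\nu2^\nu\varepsilon_\nu
\le\sum_\nu2^{-\nu}\Big(W+4\sum_{k\le2^\nu}kM_k^*\Big)\le2W+8\norm{M}_1\le CW.
\end{equation}
With $N:=2^\nu$, the inequality $M(x1_J)\le M$ yields
$$
\sum_{i\in J}\log\big(1+M_i(x1_J)^2/\varepsilon_\nu^2\big)
\le\sum_{l\le N}\log\big(1+(N/l)^4\big)
\le N\log2+4\log\frac{N^N}{N!}\le5N.
$$
Thus $x1_J$ satisfies \eqref{budget} with $\varepsilon=\varepsilon_\nu$.

As $x$ varies, the pair $(J,\varepsilon_\nu)$ takes at most $2^N(\nu+2)$ values. For
each value, pick one point from each of the sets provided by
Lemma~\ref{approx}. This produces a set $V_\nu\subset\R^\Omega$ with
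$|V_\nu|\le e^{24N}\le2^{2^{\nu+6}}$. By \eqref{cut},
$$
\dist(v(x),V_\nu)\le\tau_\nu+2e_\nu(x)+7\cdot2^{\nu/2}\varepsilon_\nu .
$$
Now \eqref{sum1}, \eqref{sum2} and \eqref{sum3} give
$\sum_\nu2^{\nu/2}\dist(v(x),V_\nu)\le CW$ for all $x\in T$. Apply \eqref{mm} to the
sequence consisting of six copies of $\{0\}$ followed by $V_0,V_1,\dots$. Since
$\norm{v(x)}_2\le2W$, we obtain $w(v(T))\le CW$. \qed

\medskip
For products of unit balls of lattices the estimate can be reversed.

\begin{cor}\label{tensor}
Let $X_k$ be lattices on $\R^{I_k}$, $T:=B_{X_1'}\times\dots\times B_{X_d'}$ and
$W_k:=\E\sup_{x\in T}\sum_{i\in I_k}|g_i|M_i(x)$. Then
$$
\frac1{\sqrt2}\max_kW_k\le
\E\norm{G_a}_{X_1\otimes_\varepsilon\dots\otimes_\varepsilon X_d}
\le C\sum_{k=1}^dW_k .
$$
\end{cor}

\proof The right inequality follows from Proposition~\ref{upper}. For the left
one fix $k$, and let $T_k$ consist of those $x\in T$ which are nonnegative outside
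$I_k$. Put $\varphi(v(x)):=(\operatorname{sgn}(x_i)M_i(x))_{i\in I_k}$ for
$x\in T_k$. The signs of the $x_i$, $i\in I_k$, are arbitrary, so
$w(\varphi(v(T_k)))=W_k$.

Let $x,y\in T_k$ and $i\in I_k$, and let $\xi,\eta$ be the $i$-th slices of $v(x)$
and $v(y)$. If $x_iy_i\ge0$, the $i$-th coordinates of $\varphi(v(x))$ and
$\varphi(v(y))$ differ by $|\,\norm{\xi}_2-\norm{\eta}_2|\le\norm{\xi-\eta}_2$.
Otherwise $\langle\xi,\eta\rangle\le0$, and they differ by
$\norm{\xi}_2+\norm{\eta}_2\le\sqrt2\,\norm{\xi-\eta}_2$. Hence $\varphi$ is well
defined and $\sqrt2$-Lipschitz, and the Sudakov--Fernique inequality applies.
\qed

\section{The case $q<p$}

We return to matrices. Set $D(A;X,Y):=\sup_{x\in B_X}\norm{\sigma_A(x)}_Y$. By
Jensen's inequality, $W(A;X,Y)\ge\sqrt{2/\pi}\,D(A;X,Y)$. The converse holds as
soon as the convexity of $X$ exceeds the concavity of $Y$.

\begin{prop}\label{convexcase}
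Let $1\le q<p<\infty$. For all lattices $X,Y$,
$$
W(A;X,Y)\le C\,\convex{p}(X)\,\concave{q}(Y)\,D(A;X,Y).
$$
\end{prop}

The tool is a factorization of Maurey--Rosenthal type \cite{maurey}. We prove it
by an extremal argument in the manner of Pisier \cite{pisier86}.

\begin{lemma}\label{factorization}
Let $1\le q<p<\infty$ and $\convex{p}(X)=\concave{q}(Y)=D(A;X,Y)=1$. There is
$f\ge0$ with $\norm{f}_Y=1$ such that
\begin{equation}\label{kfunctional}
\norm{(\sigma_A(x)-\lambda f)_+}_Y\le\lambda^{1-p/q}
\qquad\text{for all }x\in B_X,\ \lambda>0 .
\end{equation}
\end{lemma}

In other words, $\sigma_A$ is multiplication by $f$, preceded by a map which sends
$B_X$ into a bounded subset of the real interpolation space
$(Y_f,\ell_\infty)_{1-q/p,\infty}$. Here $Y_f$ is the lattice on the support of $f$
with norm $\norm{fh}_Y$.

\proof Take $x_0\in B_X$ with $\norm{\sigma_A(x_0)}_Y=1$ and put $f:=\sigma_A(x_0)$.
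Given $x$ and $\lambda$, let
$$
z:=\max(|x_0|,|x|/\lambda),\qquad h:=(\sigma_A(x)/\lambda-f)_+ .
$$
By $p$-convexity, $\norm{z}_X^p\le1+\lambda^{-p}$. Since $\sigma_A$ is monotone,
$\sigma_A(z)\ge f+h\ge(f^q+h^q)^{1/q}$. Now $q$-concavity gives
$$
1+\norm{h}_Y^q\le\norm{\sigma_A(z)}_Y^q\le(1+\lambda^{-p})^{q/p}\le1+\lambda^{-p},
$$
and this is \eqref{kfunctional}. \qed

\medskip
Here and in the next section we divide the rows into the random sets
\begin{equation}\label{levels}
R_0:=\{i\mid|g_i|\le1\},\qquad R_l:=\{i\mid2^{l-1}<|g_i|\le2^l\},\quad l\ge1 .
\end{equation}

\noindent{\em Proof} of Proposition~\ref{convexcase}. After renorming and
scaling, Lemma~\ref{factorization} applies. Put $\beta:=2q/(p-q)$. On $R_l$ we have
$|g_i|\le2^l\le1+2|g_i|$, and we use \eqref{kfunctional} there with
$\lambda=2^{\beta l}$. For $x\in B_X$, coordinatewise,
$$
|g|\cdot\sigma_A(x)\le(1+2|g|)^{1+\beta}f
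+\sum_{l\ge0}2^l\big(\sigma_A(x)-2^{\beta l}f\big)_+ .
$$
The sum has norm at most $\sum_l2^l4^{-l}=2$. The first term does not depend on
$x$, and by $q$-concavity
$$
\E\norm{(1+2|g|)^{1+\beta}f}_Y^q\le\E(1+2|g_1|)^{(1+\beta)q}\,\norm{f}_Y^q\le C .
\eqno\qed
$$

\section{The case $p\le q$}

We use the notation of Theorem~A and abbreviate $W:=W(A;\ell_p^n,\ell_q^m)$.
Testing on unit vectors shows that all columns of $A$ have $\ell_q$-norm at most
$D_1$, and all rows have $\ell_{p'}$-norm at most $D_2$.

\begin{prop}\label{hyper}
Let $1\le p\le q\le\infty$.
\begin{enumerate}
\item[(a)] If $q=\infty$, then $W\le C\,L(\rho)$.
\item[(b)] If $p\le2$ and $q<\infty$, then $W\le C\,(D_1+L(\kappa))$.
\item[(c)] If $p>2$ and $q<\infty$, then $W\le C\,(D_1+D_2+L(\rho))$.
\end{enumerate}
\end{prop}

Only (c) requires work, and we prepare it with two lemmas.

\begin{lemma}\label{columns}
If $p,q\ge2$, then $L(\kappa)\le\sqrt2\max(D_2,L(\rho))$.
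\end{lemma}

\proof Let the maximum be $1$, and let $t>0$. At most $e^{1/t^2}$ rows satisfy
$\rho_i\ge t$, and only these can contain an entry $\ge t$. Each row has
$\ell_2$-norm at most $1$, hence at most $t^{-2}$ such entries. Since
$\kappa_j=\max_ia_{ij}$, the number of $j$ with $\kappa_j\ge t$ is at most
$t^{-2}e^{1/t^2}\le e^{2/t^2}-1$. Now take $t=\kappa_j^*$. \qed

\medskip
The next lemma says that a random set meets all level sets of a positive
operator in about the expected proportion. Its proof is a Poisson version of
Maurey's empirical method \cite{pisier81}.

\begin{lemma}\label{selectors}
Let $H=(h_{ij})$ be a nonnegative $m\times n$ matrix such that $h_j:=\max_ih_{ij}$
satisfies $0<h_j\log(j+1)\le2$ for all $j$. Let $r\ge4$, and let $R$ contain each
$i\le m$ independently with probability $\delta$. Then there is a random variable
$\Lambda\ge0$ with $\E\Lambda\le C$ such that, for all $z\in\R^n_+$,
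\begin{equation}\label{count}
|\{i\in R\mid(Hz)_i\ge2\}|\le4\delta\sum_i\min\big(1,(e\,(Hz)_i)^r\big)
+4r\Lambda\norm{z}_1 .
\end{equation}
\end{lemma}

\proof For $\alpha\in\N_0^n$ put
$$
Y_i(\alpha):=\sum_j\frac{h_{ij}}{h_j}\,\alpha_j,\qquad
E_\alpha:=\{i\mid Y_i(\alpha)\ge r\},\qquad
c(\alpha):=\sum_j\alpha_j\log(j+1).
$$
Note that $E_0=\emptyset$. Let $\Lambda$ be the least nonnegative number with
\begin{equation}\label{template}
|E_\alpha\cap R|\le2\delta|E_\alpha|+\Lambda c(\alpha)\qquad\text{for all }\alpha .
\end{equation}
Since $\E e^{|E\cap R|}\le e^{2\delta|E|}$ for every fixed set $E$, we have for
$t\ge2$
$$
\PP(\Lambda>t)\le\sum_{\alpha\ne0}e^{-tc(\alpha)}
=\prod_j\big(1-(j+1)^{-t}\big)^{-1}-1\le C2^{-t}.
$$
So $\E\Lambda\le C$.

Now fix $R$ and $z$, put $u:=Hz$, and let the $\alpha_j$ be independent Poisson
variables with means $rh_jz_j$. Then $\E c(\alpha)\le2r\norm{z}_1$. The variable
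$Y_i(\alpha)$ has mean $ru_i$ and variance at most $ru_i$. If $u_i\ge2$, Chebyshev's
inequality gives
$$
\PP(i\notin E_\alpha)\le\frac{u_i}{r(u_i-1)^2}\le\frac12 .
$$
Since $h_{ij}\le h_j$, we also have
$\E e^{\theta Y_i(\alpha)}\le\exp(ru_i(e^\theta-1))$ for $\theta\ge0$. For
$0<u_i\le1$, the choice $e^\theta=1/u_i$ shows
$\PP(i\in E_\alpha)\le(eu_i)^r$. This bound is trivial for the other values of
$u_i$. Taking the expectation over $\alpha$ in \eqref{template} yields
\eqref{count}. \qed

\medskip
\noindent{\em Proof} of Proposition~\ref{hyper}. (a) Here
$W=\E\max_i|g_i|\rho_i$, so \eqref{conc} applies.

(b) We have $\sigma_A(x)_i\le(\sum_j|a_{ij}x_j|^p)^{1/p}$. Minkowski's inequality in
$\ell_{q/p}$ then gives $W\le\E\max_j\norm{(g_ia_{ij})_i}_q$. The $j$-th norm is a
$\kappa_j$-Lipschitz function of $g$ with mean at most $CD_1$. Use \eqref{conc} again.

(c) Normalize so that $\max(D_1,D_2,L(\rho))=1$, and delete the zero columns. By
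Lemma~\ref{columns} we can order rows and columns so that $(\rho_i)$ is decreasing
and
$$
\rho_i^2\log(i+1)\le1,\qquad\kappa_j^2\log(j+1)\le2,\qquad
\sum_ia_{ij}^q\le1,\qquad\sum_ja_{ij}^q\le\sum_ja_{ij}^{p'}\le1 .
$$
Put $Q:=q/2>1$, and define $\gamma>0$ by $\gamma(2-p')(Q-1)=q+1$. For $i\in R_l$, with
$R_l$ as in \eqref{levels}, let
$$
N(i):=\{j\mid a_{ij}>2^{-\gamma l}\}.
$$
This set depends only on $g_i$ and is empty for $l=0$. For $\norm{x}_p\le1$ we split
$$
\sigma_A(x)_i^2=b_i(x)+s_i(x),\qquad
b_i(x):=\sum_{j\in N(i)}a_{ij}^2x_j^2,\qquad
s_i(x):=\sum_{j\notin N(i)}a_{ij}^2x_j^2 .
$$
It suffices to bound the expected suprema over $x$ of $\sum_i|g_i|^qb_i(x)^Q$ and
of $\sum_i|g_i|^qs_i(x)^Q$.

\smallskip
{\em The large entries.} Let $\chi_{ij}$ be the indicator of the event $j\in N(i)$.
Since $q\ge p$ and $\norm{x}_p\le1$,
$$
b_i(x)^Q\le\rho_i^q\norm{x1_{N(i)}}_p^q\le\rho_i^q\sum_j\chi_{ij}|x_j|^p .
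$$
Consequently
$$
\sum_i|g_i|^qb_i(x)^Q\le\max_j\sum_i\chi_{ij}|g_i\rho_i|^q\le B^Q,\qquad
\text{where } B:=\max_j\sum_i\chi_{ij}g_i^2\rho_i^2 .
$$
If $\chi_{ij}=1$, then $a_{ij}(2|g_i|)^\gamma>1$. Hence
$$
\E\,\chi_{ij}e^{g_i^2/4}\le a_{ij}^q\,\E(2|g_i|)^{\gamma q}e^{g_i^2/4}\le Ca_{ij}^q .
$$
Suppose that $B>t$. Choose a column $j$ attaining the maximum, and let $k$ be the
least index with $\chi_{kj}=1$. Then $\sum_i\chi_{ij}g_i^2>t\log(k+1)$. By Markov's
inequality and independence, for $t\ge8$,
\begin{align*}
\PP(B>t)&\le\sum_{k,j}(k+1)^{-t/4}\,
\E\,\chi_{kj}\exp\Big(\frac14\sum_i\chi_{ij}g_i^2\Big)\\
&\le\sum_k(k+1)^{-t/4}\sum_jCa_{kj}^q\prod_{i\ne k}(1+Ca_{ij}^q)
\le C2^{-t/4}.
\end{align*}
Thus $\E B^Q\le C$.

\smallskip
{\em The small entries.} Put $H:=(a_{ij}^2)$ and $z:=(x_j^2)$. Then
$\sum_jz_j^Q\le1$ and $\sum_i(Hz)_i^Q\le1$. Apply Lemma~\ref{selectors} to $H$, with
$r:=2q$ and $R:=R_l$. Denote the corresponding probability and random variable by
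$\delta_l$ and $\Lambda_l$. For $i\in R_l$,
$$
\sum_{j\notin N(i)}a_{ij}^2\le2^{-\gamma l(2-p')}=:\beta_l .
$$
Given $\lambda>0$, let $z^\lambda$ keep those coordinates of $z$ which exceed
$\lambda/\beta_l$, and set the others to zero. Then
$s_i(x)\le\lambda+(Hz^\lambda)_i$ for $i\in R_l$. So \eqref{count}, applied to
$z^\lambda/\lambda$, gives
$$
|\{i\in R_l\mid s_i(x)>3\lambda\}|
\le4\delta_l\sum_i\min\big(1,(e\,(Hz)_i/\lambda)^r\big)
+\frac{4r\Lambda_l}\lambda\sum_{j:\,\beta_lz_j>\lambda}z_j .
$$
Multiply by $\lambda^{Q-1}$ and integrate over $(0,\infty)$. As $1<Q<r$,
$$
\sum_{i\in R_l}s_i(x)^Q\le C\delta_l\sum_i(Hz)_i^Q+C\Lambda_l\beta_l^{Q-1}\sum_jz_j^Q
\le C\delta_l+C\Lambda_l2^{-l(q+1)} .
$$
The right side does not depend on $x$. Therefore
$$
\E\sup_x\sum_i|g_i|^qs_i(x)^Q
\le C\sum_{l\ge0}\big(2^{lq}\delta_l+2^{-l}\,\E\Lambda_l\big)\le C .
\eqno\qed
$$

\section{The proof of the theorems}

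{\em Proof} of Theorem~B. Apply Corollary~\ref{tensor} with $d=2$, $X_1=Y$ and
$X_2=X'$. The injective norm is then the norm of $G_A:X\to Y$. For the pair
$(y,x)$, the $i$-th row of $v(y,x)$ has Euclidean norm $|y_i|\,\sigma_A(x)_i$. Taking
the supremum over $y\in B_{Y'}$ shows $W_1=W(A;X,Y)$. In the same way,
$W_2=W(A^t;Y',X')$. \qed

\medskip
\noindent{\em Proof} of Theorem~A. By Theorem~B the left side of \eqref{main} is
equivalent to $W_1+W_2$, where
$$
W_1=W(A;\ell_p^n,\ell_q^m),\qquad W_2=W(A^t;\ell_{q'}^m,\ell_{p'}^n).
$$
Passing from $(A,p,q)$ to $(A^t,q',p')$ preserves the order of the exponents. It
interchanges $W_1$ with $W_2$, $D_1$ with $D_2$, and $\rho$ with $\kappa$.

We have $W_1\ge\sqrt{2/\pi}\,D_1$ and $W_1\ge\E\max_i|g_i|\rho_i\asymp L(\rho)$, and
similarly for $W_2$. Also, the norm of $G_A$ dominates each of its entries. This
proves the lower estimate in all four cases.

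If $q<p$, choose a finite $p_1\in(q,p]$. Then
$\convex{p_1}(\ell_p^n)=\concave{q}(\ell_q^m)=1$, so Proposition~\ref{convexcase} gives
$W_1\le CD_1$. By symmetry, $W_2\le CD_2$.

If $p\le q$, Proposition~\ref{hyper} and its transposed version give
$$
W_1+W_2\le C\,\big(D_1+D_2+L(\rho)+L(\kappa)\big).
$$
For $2\le p\le q$ the term $L(\kappa)$ can be dropped by Lemma~\ref{columns}. For
$p\le q\le2$ the same lemma, applied to $A^t$, removes $L(\rho)$. For $p\le2\le q$,
select a largest entry in each row, or in each column. Then \eqref{conc} shows
that $L(\rho)$ and $L(\kappa)$ are at most $C\,\E\max_{i,j}|a_{ij}g_{ij}|$. \qed

\medskip
The same arguments extend the theorems of \cite{lvhy} and \cite{ls} to tensors. A
$k$-fibre of $a$ is a vector in $\R^{I_k}$ obtained by fixing all indices except the
$k$-th.

\begin{cor}\label{tensorlq}
Let $2\le q_1,\dots,q_d<\infty$. With constants depending only on these exponents
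and on $d$,
$$
\E\norm{G_a}_{\ell_{q_1}\otimes_\varepsilon\dots\otimes_\varepsilon\ell_{q_d}}
\asymp\sum_{k=1}^d\ \max_{F\text{ a $k$-fibre}}\norm{F}_{q_k}
+\E\max_\omega|a_\omega g_\omega| .
$$
\end{cor}

\proof The lower estimate follows by testing on single fibres and single
entries. For the upper one, let $A_k$ be the matrix whose columns are the
$k$-fibres of $a$. The unit balls of the spaces $\ell_{q_l'}$ lie in the Euclidean
ball, and so does a tensor product of vectors taken from them. In
Corollary~\ref{tensor} we therefore have $W_k\le W(A_k;\ell_2,\ell_{q_k})$. Now apply
Proposition~\ref{hyper}(b) to $A_k$. Here $D_1$ is the largest $\ell_{q_k}$-norm of a
column, by the triangle inequality in $\ell_{q_k/2}$, and
$L(\kappa)\le C\,\E\max_\omega|a_\omega g_\omega|$ as above. \qed

\medskip
In the Euclidean case $q_1=\dots=q_d=2$, this turns Boedihardjo's upper bound
\cite{boed}, which contains a squared logarithm of the dimension, into a two-sided
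dimension-free estimate. We have not tried to optimize the dependence on $d$.

\end{document}
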